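\documentclass[10pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}

\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\KL}[2]{\mathrm{KL}(#1\,\Vert\,#2)}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tPsi}{\widetilde{\Psi}}
\newcommand{\tD}{\widetilde{D}}
\newcommand{\tK}{\widetilde{K}}
\newcommand{\tbeta}{\widetilde{\beta}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\arabic{section}.\arabic{equation}}

\title{The Optimal Sample Complexity of the\\ Restricted Biorthogonality Property}
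\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Oblique pursuits recover sparse signals from random samples of a frame, even if the frame is not tight and the sampling is not uniform. Their guarantees rest on the restricted biorthogonality property (RBOP), a two-matrix extension of the restricted isometry property (RIP). Lee, Bresler, and Junge obtained the RBOP of order $s$ and accuracy $\delta$ in dimension $n$ from $m=O(\delta^{-2}s\ln^2 s\ln n\ln m)$ measurements. For the RIP of flat unitary matrices at fixed accuracy, the optimal number was recently found by Burstein, Iosevich, and Krause, who left the dependence on $\delta$ open.

We show that the RBOP holds with probability $1-\eta$ for
$m=O\big((\sigma^2\delta^{-2}+B\delta^{-1})\,s\,[\ln(es)\ln(en/s)+\ln\eta^{-1}]\big)$,
where $\sigma^2$ is a variance parameter and $B$ is an incoherence parameter. In particular, an orthonormal system bounded by $K$ has the RIP for $m=O(K^2\delta^{-2}s\ln(es)\ln(en/s))$. A lower bound shows that this is optimal in $K$, $\delta$, $s$, and $n$ simultaneously, for all $2\le s\le n$. The proof replaces covering numbers by a martingale along which a strong data processing inequality holds.
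\end{abstract}

\section{Introduction}
\label{sec:intro}

\subsection{Compressed Sensing with Random Frame Matrices}

The task in compressed sensing is to estimate an $s$-sparse vector $x^\star\in\K^n$, where $\K=\mathbb{R}$ or $\mathbb{C}$, from
\[
y=\Psi x^\star+z .
\]
Here $z$ is noise, and $\Psi=AD$ is the product of a sensing matrix $A\in\K^{m\times d}$ and a dictionary $D\in\K^{d\times n}$. In Fourier imaging and related problems, the rows of $A$ are drawn from a frame $(\phi_\omega)_{\omega\in\Omega}$ indexed by a probability space $(\Omega,\mu)$. The matrix $\E\Psi^*\Psi$ can then be far from the identity, and $\Psi^*y$ can be a poor estimate of $x^\star$. Lee, Bresler, and Junge \cite{LBJ} therefore studied greedy algorithms that use a second matrix $\tPsi$, and measured the quality of the pair as follows.

\begin{definition}[\cite{LBJ}]
For $M\in\K^{n\times n}$, the \emph{restricted biorthogonality constant} of order $s$ is
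\[
\theta_s(M)\triangleq\max_{|J|\le s}\norm{\Pi_J(M-I_n)\Pi_J},
\]
where $\Pi_J$ projects onto the coordinates in $J$.
\end{definition}

One speaks of the \emph{restricted biorthogonality property} (RBOP) when $\theta_s(\tPsi^*\Psi)$ is small. The case $\tPsi=\Psi$ is the \emph{restricted isometry property} (RIP), with constant $\delta_s(\Psi)=\theta_s(\Psi^*\Psi)$. The main probabilistic result of \cite{LBJ}, Theorem~3.1 there, concerns matrices with independent and identically distributed (i.i.d.) bounded rows. It gives $\theta_s(\tPsi^*\Psi)<\delta+\theta_s(\E\tPsi^*\Psi)$ with high probability when, up to incoherence and conditioning factors,
\begin{equation}
m\gtrsim\delta^{-2}s(\ln s)^2\ln n\ln m .
\label{eq:old}
\end{equation}

\subsection{Motivation: Gaps in the Known Estimates}

Condition (\ref{eq:old}) extends the RIP analysis of \cite{CT06,RV08,Rau10}. The Hermitian case has since been improved in \cite{CGV13,Bou14,HR17}, where Haviv and Regev reached $O(s\ln^2s\ln n)$ rows for fixed $\delta$. For general systems bounded by $K$, the best estimate known to us is that of Brugiapaglia, Dirksen, Jung, and Rauhut \cite{BDJR}; see Table~\ref{tab:compare}.

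The work closest to ours is by Burstein, Iosevich, and Krause \cite{BIK}. They consider $n\times n$ matrices with orthogonal columns and unimodular entries, and prove that $O(\delta^{-5}s\ln(2s/\delta)\ln(2en/s))$ random rows suffice. They remark that $\delta^{-5}$ can be lowered to $\delta^{-2}\ln(2/\delta)$ with further work, and state that the sharp dependence on $\delta$ is open. For fixed $\delta$, their result matches the lower bound of B{\l}asiok, Lopatto, Luh, Marcinek, and Rao \cite{BLLMR} for Walsh matrices, which applies when $\min(s,n/s)\ge\log^{12}n$.

Thus the optimal dependence on $\delta$ has not been determined even for flat unitary matrices. Moreover, these improvements concern a single matrix. For a pair $(\Psi,\tPsi)$ one also wants to know how the incoherence of the two matrices interacts with their conditioning, since this determines the price of nonuniform sampling and of a non-tight frame.

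\begin{table}[htb]
\caption{Number of measurements for $\delta_s(\Psi)\le\delta$ in an orthonormal system bounded by $K$, up to constants.}
\label{tab:compare}
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l||l|l}
\hline
Reference & Number of measurements & Scope\\\hline\hline
\cite{LBJ} & $K^2\delta^{-2}s\ln^2s\,\ln n\,\ln m$ & RIP and RBOP\\
\cite{BDJR} & $K^2\delta^{-2}s\ln^2(sK^2/\delta)\ln(en)$ & RIP\\
\cite{BIK}, theorem & $\delta^{-5}s\ln(2s/\delta)\ln(2en/s)$ & RIP, square matrices, $K=1$\\
\cite{BIK}, remark & $\delta^{-2}\ln(2/\delta)\,s\ln(2s/\delta)\ln(2en/s)$ & RIP, square matrices, $K=1$\\\hline
This paper & $K^2\delta^{-2}s\ln(es)\ln(en/s)$ & RIP and RBOP; also necessary\\\hline
\end{tabular}
\end{table}

\subsection{Contributions}

We determine the number of measurements up to a universal constant. Let
\[
\Gamma_s\triangleq s\ln(es)\ln(en/s).
\]
The next two statements are simplified forms of Theorems~\ref{thm:main} and \ref{thm:lower}. In both, $(\xi_k,\zeta_k)_{k=1}^m$ are i.i.d. copies of a pair $(\xi,\zeta)$ of random vectors, and $\xi_k^*$ and $\zeta_k^*$ are the rows of $\sqrt m\,\Psi$ and $\sqrt m\,\tPsi$.

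\begin{theorem}
\label{thm:simple}
Suppose that $\norm{\xi}_\infty\norm{\zeta}_\infty\le B$, and that every $s$-sparse unit vector $x$ satisfies
$\E\norm{\zeta}_\infty^2|\xi^*x|^2\le\sigma^2$ and $\E\norm{\xi}_\infty^2|\zeta^*x|^2\le\sigma^2$. If
\begin{equation}
m\ge C\big(\sigma^2\delta^{-2}+B\delta^{-1}\big)\big(\Gamma_s+s\ln\eta^{-1}\big),
\label{eq:m}
\end{equation}
then $\theta_s(\tPsi^*\Psi)\le\delta+\theta_s(\E\tPsi^*\Psi)$ with probability at least $1-\eta$.
\end{theorem}

\begin{theorem}
Let $2\le s\le n$ and $1\le B\le\sigma^2\le B^2$. There is a pair $(\xi,\zeta)$ as in Theorem~\ref{thm:simple}, with $\E\tPsi^*\Psi=I_n$, for which (\ref{eq:m}) with a smaller universal constant is necessary, for all $\delta$ and $\eta$ below a universal threshold. If $\sigma^2=B$, then one can take $\tPsi=\Psi$.
\end{theorem}

An orthonormal system bounded by $K$ has $\sigma^2=B=K^2$. The two theorems then give the last row of Table~\ref{tab:compare} and answer the question of \cite{BIK}. For fixed $\delta$ and flat unitary matrices, the order of our upper bound is the one already obtained there. What is new is the exact dependence on $\delta$ and $K$, the extension to arbitrary bounded non-Hermitian and anisotropic pairs, and the lower bound in the full range of $\delta$ and $s$.

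Two ideas in our proof appear in \cite{BIK}: a sparse vector is represented by a probability vector of relative entropy $O(\ln(en/s))$, and all scales are charged to this one entropy budget. There the budget controls the corrections made by a mirror descent algorithm, and the records of these corrections are counted. We do not discretize or count. Instead, we reveal the maximizer of a Gaussian process gradually, through channels that solve an information bottleneck problem, and expand its square along the resulting martingale. This avoids all logarithms of $\delta$, $K$, and $m$.

The tools for this step also have predecessors. The bottleneck problem and its solution by convex envelopes go back to Witsenhausen and Wyner \cite{WW75}. Its link with strong data processing and hypercontractivity comes from \cite{AG76,AGKN}. Chaining with mutual information was developed in \cite{AAV18,ZTL22}, and chaining along penalized minimizers in \cite{vH18}. Decompositions of a measure at low entropy cost were combined with transportation bounds in \cite{Eld18,Aus19}. The use of convexity to save logarithms in quadratic processes is familiar from \cite{GMPT}.

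\subsection{Organization of the Paper}

Section~\ref{sec:alg} recalls how the RBOP leads to recovery. Section~\ref{sec:rbop} states the general estimate and applies it to frames and to orthonormal systems. Section~\ref{sec:lower} contains the lower bound, and Section~\ref{sec:conclusion} closes with open questions. The longer proofs are in the Appendix.

\subsection{Notation}

We write $[n]=\{1,\ldots,n\}$ and assume $s\in[n]$, $\delta>0$, and $\eta\in(0,1)$. The letters $C$ and $c$ denote positive universal constants, which may change from line to line. The spectral norm is $\norm{\cdot}$, and $M_J$ consists of the columns of $M$ indexed by $J$. Let $\Sigma_s$ be the set of $s$-sparse $x\in\K^n$ with $\norm{x}_2\le1$, and define the norm
\[
\norm{M}_{(s)}\triangleq\max_{x,x'\in\Sigma_s}|x'^*Mx| .
\]
Then $\theta_s(M)\le\theta_s(M')+\norm{M-M'}_{(s)}$. If $M$ is positive semidefinite, then $\norm{M}_{(s)}=\max_{x\in\Sigma_s}x^*Mx$. Shannon entropy is $\mathsf H$ and relative entropy is $\mathrm{KL}$, both with natural logarithms. Functions of a vector, such as $a^2$ and $e^{ta}$, act entrywise. Throughout, $g=(g_k)_{k=1}^m$ is a standard Gaussian vector in $\mathbb{R}^m$.

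\section{Oblique Pursuit Algorithms}
\label{sec:alg}

We leave the algorithms of \cite{LBJ} unchanged. The convergence conditions given there for the iterative algorithms have the form $\theta_{ks}(\tPsi^*\Psi)<c$ with $k\le4$, so our estimates apply to each of them. To have one complete guarantee at hand, we recall oblique iterative hard thresholding (ObIHT). It starts from $x_0=0$ and iterates
\[
x_{t+1}=H_s\big(x_t+\tPsi^*(y-\Psi x_t)\big),
\]
where $H_s$ keeps $s$ entries of largest modulus. The following bound is the ObIHT case of \cite[Theorem~2.9]{LBJ}, which builds on \cite{BD09}. We include the short argument.

\begin{proposition}[ObIHT]
\label{prop:iht}
If $x^\star$ is $s$-sparse and $y=\Psi x^\star+z$, then
\[
\norm{x_{t+1}-x^\star}_2\le2\theta_{3s}(\tPsi^*\Psi)\norm{x_t-x^\star}_2+2\max_{|J|\le3s}\norm{\tPsi_J^*z}_2 .
\]
\end{proposition}

\begin{IEEEproof}[Proof of Proposition~\ref{prop:iht}]
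Let $u=x_t+\tPsi^*(y-\Psi x_t)$, and let $J$ be the union of the supports of $x_t$, $x_{t+1}$, and $x^\star$. Since $x_{t+1}$ is a best $s$-sparse approximation of $u$, we have $\norm{\Pi_Ju-x_{t+1}}_2\le\norm{\Pi_Ju-x^\star}_2$. Hence $\norm{x_{t+1}-x^\star}_2\le2\norm{\Pi_Ju-x^\star}_2$. Finally,
$\Pi_Ju-x^\star=\Pi_J(I_n-\tPsi^*\Psi)\Pi_J(x_t-x^\star)+\Pi_J\tPsi^*z$.
\end{IEEEproof}

The accuracy of the RBOP therefore bounds the rate of convergence, in addition to ensuring that convergence takes place.

\section{Restricted Biorthogonality Property}
\label{sec:rbop}

We first give the estimate for arbitrary independent rows, and then evaluate its two parameters in concrete models.

\subsection{General Estimate}

\begin{theorem}
\label{thm:main}
Let $(\xi_k,\zeta_k)$, $k\in[m]$, be independent pairs of random vectors in $\K^n$. The two vectors in a pair may be dependent. Let $\Psi$ and $\tPsi$ have rows $\xi_k^*/\sqrt m$ and $\zeta_k^*/\sqrt m$. Suppose that $\norm{\xi_k}_\infty\norm{\zeta_k}_\infty\le B$ almost surely, and that
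\begin{equation}
\Big\Vert\frac1m\sum_{k=1}^m\E\norm{\zeta_k}_\infty^2\xi_k\xi_k^*\Big\Vert_{(s)}\le\sigma^2,
\qquad
\Big\Vert\frac1m\sum_{k=1}^m\E\norm{\xi_k}_\infty^2\zeta_k\zeta_k^*\Big\Vert_{(s)}\le\sigma^2 .
\label{eq:sigma}
\end{equation}
Then, for every $\ell>0$, with probability at least $1-e^{-\ell}$,
\begin{equation}
\norm{\tPsi^*\Psi-\E\tPsi^*\Psi}_{(s)}\le C\left(\sigma\sqrt{\frac{\Gamma_s+s\ell}{m}}+B\,\frac{\Gamma_s+s\ell}{m}\right).
\label{eq:tail}
\end{equation}
In particular, (\ref{eq:m}) implies that $\theta_s(\tPsi^*\Psi)\le\delta+\theta_s(\E\tPsi^*\Psi)$ with probability at least $1-\eta$.
\end{theorem}

\begin{IEEEproof}
See Appendix~\ref{app:main}.
\end{IEEEproof}

The parameters $B$ and $\sigma$ do not change if $(\xi_k,\zeta_k)$ is replaced by $(t_k\xi_k,\zeta_k/t_k)$, where $t_k>0$ may depend on the pair. Neither does $\tPsi^*\Psi$. Hence it is immaterial which of the two matrices carries the density compensation.

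The main ingredient is a Khintchine-type inequality for fixed vectors. It takes the place of the Rudelson--Vershynin lemma \cite{RV08} and of its non-Hermitian version in \cite{LBJ}. The number $m$ of summands does not appear in its constant.

\begin{theorem}
\label{thm:khintchine}
For fixed $\xi_k,\zeta_k\in\K^n$, let
\[
Q^2\triangleq\max\bigg\{\Big\Vert\sum_{k=1}^m\norm{\zeta_k}_\infty^2\xi_k\xi_k^*\Big\Vert_{(s)},\ \Big\Vert\sum_{k=1}^m\norm{\xi_k}_\infty^2\zeta_k\zeta_k^*\Big\Vert_{(s)}\bigg\}.
\]
Then
\[
\E\Big\Vert\sum_{k=1}^mg_k\zeta_k\xi_k^*\Big\Vert_{(s)}\le1250\,Q\sqrt{\Gamma_s}.
\]
\end{theorem}

\begin{IEEEproof}
See Appendices~\ref{app:split}--\ref{app:khintchine}.
\end{IEEEproof}

\begin{remark}
Under the hypotheses $\norm{\xi_k}_\infty\le K$ and $\norm{\zeta_k}_\infty\le\tK$ of \cite{LBJ}, Theorem~\ref{thm:main} applies with
\[
B=K\tK,\qquad
\sigma^2=\max\big\{\tK^2[1+\theta_s(\E\Psi^*\Psi)],\ K^2[1+\theta_s(\E\tPsi^*\tPsi)]\big\}.
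\]
Both are at most the prefactor in \cite[Corollary~3.3]{LBJ}, from which the RBOP of frames is derived there.

Note that $K$ is paired here with the covariance of $\tPsi$. The statement of \cite[Theorem~3.1]{LBJ} pairs $K$ with the covariance of $\Psi$, and $\tK$ with that of $\tPsi$, which cannot hold in general. To see this, let $n=s$, let $\zeta_k$ be the all-ones vector, and let $\xi_k$ have independent symmetric entries $\pm s^{1/4}$. The uncrossed condition allows $m=\lceil s^{9/4}\rceil$ for large $s$. But $\E\tPsi^*\Psi=0$, whereas $\norm{\tPsi^*\Psi}=\sqrt s\,\norm{m^{-1}\sum_k\xi_k}_2$ is of order $s^{1/8}$ with high probability.
\end{remark}

\subsection{Case I: Sampled Frame and General Dictionary}

We use the construction of \cite{LBJ}. Let $(\phi_\omega)$ and $(\widetilde\phi_\omega)$ be frames in $\K^d$, with synthesis operators $\Phi$ and $\widetilde\Phi$, such that $\widetilde\Phi\Phi^*=\int\widetilde\phi_\omega\phi_\omega^*\,d\mu=I_d$. Let $D,\tD\in\K^{d\times n}$. Draw $\omega_1,\ldots,\omega_m$ independently from a probability measure $\nu$ with density $\nu'=d\nu/d\mu>0$, and define $\Psi$ and $\tPsi$ through
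\begin{equation}
\xi_k=D^*\phi_{\omega_k},\qquad\zeta_k=\tD^*\widetilde\phi_{\omega_k}/\nu'(\omega_k).
\label{eq:frame}
\end{equation}
Then $\E\tPsi^*\Psi=\tD^*D$. We measure incoherence relative to the density, as in \cite{KW14}, by
\[
K_\nu^2\triangleq\sup_\omega\frac{\norm{D^*\phi_\omega}_\infty^2}{\nu'(\omega)},\qquad
\tK_\nu^2\triangleq\sup_\omega\frac{\norm{\tD^*\widetilde\phi_\omega}_\infty^2}{\nu'(\omega)} .
\]
Conditioning is measured by $\beta\triangleq\norm{D^*\Phi\Phi^*D}_{(s)}$ and $\tbeta\triangleq\norm{\tD^*\widetilde\Phi\widetilde\Phi^*\tD}_{(s)}$, which do not depend on $\nu$. Let $W$ be the diagonal matrix with entries $\nu'(\omega_k)^{-1/2}$, and let $\widehat\Psi\triangleq W^{-1}\tPsi$.

\begin{theorem}
\label{thm:frame}
Let $\Xi\triangleq\max\{\tK_\nu^2\beta,\,K_\nu^2\tbeta\}$ and $0<\delta\le1-\theta_s(\tD^*D)$. If
\[
m\ge C\,\Xi\,\delta^{-2}\big(\Gamma_s+s\ln\eta^{-1}\big),
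\]
then, with probability at least $1-\eta$,
\[
\theta_s(\tPsi^*\Psi)\le\delta+\theta_s(\tD^*D)
\quad\text{and}\quad
\norm{\widehat\Psi^*\widehat\Psi}_{(s)}\le2\tbeta .
\]
\end{theorem}

\begin{IEEEproof}
See Appendix~\ref{app:frame}.
\end{IEEEproof}

If $D$ has full column rank, the choice $\tD=D(D^*D)^{-1}$ gives $\theta_s(\tD^*D)=0$. If $D$ is overcomplete, the choice $\tD=D$ gives $\theta_s(\tD^*D)=\delta_s(D)$. These are the settings of \cite[Theorems~3.5 and 3.7]{LBJ}. Since $\tPsi^*z=\widehat\Psi^*Wz$, Proposition~\ref{prop:iht} yields the following guarantee.

\begin{corollary}
Suppose that $3s\le n$ and that the hypotheses of Theorem~\ref{thm:frame} hold with $3s$ in place of $s$, including in $\beta$ and $\tbeta$. With probability at least $1-\eta$, for all $s$-sparse $x^\star$ and all $z$, the iterates of ObIHT satisfy
\[
\norm{x_{t+1}-x^\star}_2\le2\big[\delta+\theta_{3s}(\tD^*D)\big]\norm{x_t-x^\star}_2+(8\tbeta)^{1/2}\norm{Wz}_2 .
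\]
\end{corollary}

\begin{example}
The imaging system of \cite[Example~3.6]{LBJ} has a tight Fourier frame and a square dictionary with $\delta_n(D)=0.6$ and $\norm{(D^*D)^{-1}}_{\ell_1\to\ell_1}=2.13$. Let $K=\sup_\omega\norm{D^*\phi_\omega}_\infty$ and $\nu_{\min}=\inf\nu'$. Then $\beta\le1.6$, $\tbeta\le2.5$, $K_\nu^2\le K^2/\nu_{\min}$, and $\tK_\nu\le2.13K_\nu$. Hence $\Xi\le7.3K^2\nu_{\min}^{-1}$. The corresponding factor in \cite{LBJ} is at least of order $K^2\nu_{\min}^{-6}$.
\end{example}

\subsection{Case II: Sampled Bounded Orthonormal System}

The Hermitian case gives the RIP. We state it for the signal class and the sampling models of \cite{BIK} as well.

\begin{corollary}
\label{cor:bos}
Let the rows of $\sqrt m\,\Psi$ be obtained in one of the following ways.
\begin{enumerate}
\item They are i.i.d. copies of $\xi^*$, where $\E\xi\xi^*=I_n$ and $\norm{\xi}_\infty\le K$.
\item They are rows of a matrix $F\in\K^{n\times n}$ with $F^*F=nI_n$ and $\max_{i,j}|F_{ij}|\le K$, each kept independently with probability $m/n\le1$.
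\item They form a uniformly random set of $m$ distinct rows of such a matrix $F$.
\end{enumerate}
If $\delta<1$ and $m\ge CK^2\delta^{-2}(\Gamma_s+s\ln\eta^{-1})$, then, with probability at least $1-\eta$,
\[
\big|\norm{\Psi x}_2^2-\norm{x}_2^2\big|\le\delta\norm{x}_2^2
\quad\text{whenever }\norm{x}_1\le\sqrt s\,\norm{x}_2 .
\]
In particular, $\delta_s(\Psi)\le\delta$.
\end{corollary}

\begin{IEEEproof}
See Appendix~\ref{app:bos}.
\end{IEEEproof}

Since $s\ln n\le\Gamma_s$, a failure probability $n^{-a}$ costs only a factor $1+a$.

\section{Optimality of the Estimate}
\label{sec:lower}

The extremal example is a Walsh system with random weights. Label the $n$ coordinates by distinct elements $u$ of $\mathbb{F}_2^{b+1}$, where $b=\lfloor\log_2n\rfloor$, so that the labels include a subspace of dimension $b$. For $\omega$ uniform on $\mathbb{F}_2^{b+1}$, let $(\phi_\omega)_u=(-1)^{u\cdot\omega}$. Given $1\le B\le\sigma^2\le B^2$, let $\chi\in\{-1,0,1\}$ be independent of $\omega$, with $\E\chi=1/B$ and $\E\chi^2=\sigma^2/B^2$. Put
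\begin{equation}
\xi=\sqrt B\,|\chi|\,\phi_\omega,\qquad\zeta=\sqrt B\,\chi\,\phi_\omega .
\label{eq:walsh}
\end{equation}
Independent copies of this pair satisfy $\E\tPsi^*\Psi=I_n$ and the hypotheses of Theorem~\ref{thm:main}. If $\sigma^2=B=K^2$, then $\xi=\zeta$ is an orthonormal system bounded by $K$. For $K=1$ it is the Walsh system itself.

\begin{theorem}
\label{thm:lower}
There is a universal $c_0>0$ with the following property. Let $2\le s\le n$ and $\delta,\eta\in(0,c_0)$, and let $\Psi$ and $\tPsi$ be formed from $m$ independent copies of (\ref{eq:walsh}). If $\theta_s(\tPsi^*\Psi)\le\delta$ with probability at least $1-\eta$, then
\[
m\ge c_0\,\sigma^2\delta^{-2}\big(\Gamma_s+s\ln\eta^{-1}\big).
\]
\end{theorem}

\begin{IEEEproof}
See Appendix~\ref{app:lower}.
\end{IEEEproof}

In this range $B\delta^{-1}\le\sigma^2\delta^{-2}$, so the theorem matches (\ref{eq:m}). The test vectors are supported on subspaces, an idea taken from \cite{BLLMR}. That paper finds a sparse vector in the kernel, which is a stronger failure than ours. We use Sudakov minoration in place of its second moment calculation. This detects deviations of any size $\delta$ and needs no restriction on $s$.

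\section{Conclusion}
\label{sec:conclusion}

For independent bounded rows, the restricted biorthogonality constant exceeds that of the mean by $O(\sigma\sqrt{\Gamma_s/m}+B\Gamma_s/m)$, and the leading term is attained. This lowers the number of measurements in the guarantees for oblique pursuits, and it determines the worst-case sample complexity of the RIP for bounded orthonormal systems. We have not tried to optimize the universal constants. The optimality refers to the class of all systems with given parameters, and a particular system may do better. For example, our results do not decide whether the factor $\ln(es)$ is needed for the discrete Fourier transform of prime order.

\appendix
\renewcommand{\theequation}{A.\arabic{equation}}
\renewcommand{\thetheorem}{A.\arabic{theorem}}
\setcounter{equation}{0}
\setcounter{theorem}{0}

\subsection{Preliminaries for the Appendix}

We use two elementary identities for probability vectors on a finite set. The first is the Gibbs variational formula
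\begin{equation}
\ln\ip{e^h}{q}=\max_p\big\{\ip{h}{p}-\KL{p}{q}\big\}.
\label{eq:gibbs}
\end{equation}
The second holds for a mixture $p=\sum_u\alpha_up^u$ and any strictly positive $q$:
\begin{equation}
\sum_u\alpha_u\KL{p^u}{p}=\mathsf H(p)-\sum_u\alpha_u\mathsf H(p^u)=\sum_u\alpha_u\KL{p^u}{q}-\KL{p}{q}.
\label{eq:mixture}
\end{equation}
We also use the standard symmetrization inequalities \cite{LT91}. For independent integrable $Y_k$ in a finite-dimensional normed space, and independent random signs $\epsilon_k$,
\begin{equation}
\frac12\E\Big\Vert\sum_k\epsilon_k(Y_k-\E Y_k)\Big\Vert\le\E\Big\Vert\sum_k(Y_k-\E Y_k)\Big\Vert\le\sqrt{2\pi}\,\E\Big\Vert\sum_kg_kY_k\Big\Vert .
\label{eq:sym}
\end{equation}
Three deeper results are quoted from the literature.

\begin{lemma}[Transportation inequality \cite{Tal96}]
\label{lem:T2}
Let $G$ be a random vector in $\mathbb{R}^m$ whose law has relative entropy $\iota$ with respect to the standard Gaussian measure. Then $G$ can be coupled with a standard Gaussian vector $G'$ so that $\E\norm{G-G'}_2^2\le2\iota$.
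\end{lemma}

\begin{lemma}[Klein and Rio \cite{KR05}]
\label{lem:KR}
Let $Z=\sup_f\sum_kf_k(Y_k)$, where the $Y_k$ are independent and $f=(f_k)$ ranges over a countable class. Suppose that $\E f_k(Y_k)=0$, $|f_k|\le\kappa$, and $\sum_k\E f_k(Y_k)^2\le v$ for all $f$. Then $\operatorname{Var}Z\le v+2\kappa\E Z$ and, for $t>0$,
\[
\Prob(Z\ge\E Z+t)\le\exp\Big(-\frac{t^2}{2v+4\kappa\E Z+3\kappa t}\Big).
\]
\end{lemma}

\begin{lemma}[{Sudakov minoration for signs \cite[Ch.~6]{Tal21}}]
\label{lem:sudakov}
If $t_1,\ldots,t_M\in[-1,1]^m$ have pairwise Euclidean distances at least $a$, then
$\E\max_i\sum_k\epsilon_k(t_i)_k\ge c\min\{a\sqrt{\ln M},\,a^2\}$.
\end{lemma}

\subsection{Decomposition into Contracting Measures}
\label{app:split}

Let $T$ be a finite set of probability vectors on $[N]$. For a probability measure $\pi$ on $T$, its barycenter $\bar\pi\triangleq\sum_{p\in T}\pi(p)\,p$ is again a probability vector on $[N]$.

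\begin{definition}
Let $\lambda>0$. The measure $\pi$ is \emph{$\lambda$-contracting} if $\KL{\bar\rho}{\bar\pi}\le\lambda\,\KL{\rho}{\pi}$ for every probability measure $\rho$ on $T$.
\end{definition}

Every $\pi$ is $1$-contracting, by the data processing inequality. The next lemma obtains any smaller $\lambda$ at a controlled cost. Its proof uses the convex envelope method of \cite{WW75,AGKN}.

\begin{lemma}
\label{lem:split}
For each $\lambda>0$, every $\pi$ is a finite mixture $\sum_u\alpha_u\pi^u$, with $\alpha_u>0$, of $\lambda$-contracting measures such that
\begin{equation}
\lambda\sum_u\alpha_u\KL{\pi^u}{\pi}\le\sum_u\alpha_u\KL{\bar\pi^u}{\bar\pi}.
\label{eq:cost}
\end{equation}
\end{lemma}

\begin{IEEEproof}[Proof of Lemma~\ref{lem:split}]
Let $F(\rho)=\mathsf H(\bar\rho)-\lambda\mathsf H(\rho)$. The graph of $F$ is a compact subset of a finite-dimensional space, and so is its convex hull. Hence some finite mixture $\pi=\sum_u\alpha_u\pi^u$ minimizes $\sum_u\alpha_uF(\pi^u)$ among all finite mixtures equal to $\pi$. By (\ref{eq:mixture}), any mixture satisfies
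\begin{equation}
\sum_u\alpha_uF(\pi^u)-F(\pi)=\sum_u\alpha_u\big[\lambda\KL{\pi^u}{\pi}-\KL{\bar\pi^u}{\bar\pi}\big].
\label{eq:F}
\end{equation}
Comparing the minimizer with the one-term mixture gives (\ref{eq:cost}).

Fix $u$ and a measure $\rho$ with $\KL{\rho}{\pi^u}<\infty$. For small $t>0$, $\rho_t=(\pi^u-t\rho)/(1-t)$ is a probability measure. By minimality, splitting $\pi^u$ as $t\rho+(1-t)\rho_t$ cannot lower the objective. Apply (\ref{eq:F}) to this splitting and drop one nonpositive term to get
\[
0\le t\big[\lambda\KL{\rho}{\pi^u}-\KL{\bar\rho}{\bar\pi^u}\big]+(1-t)\lambda\KL{\rho_t}{\pi^u}.
\]
Summing over the support of $\pi^u$, we have $\KL{\rho_t}{\pi^u}\le\sum_p(\rho_t(p)-\pi^u(p))^2/\pi^u(p)=O(t^2)$. Dividing by $t$ and letting $t\to0$ shows that $\pi^u$ is $\lambda$-contracting.
\end{IEEEproof}

Under a contracting measure, every bounded linear functional is concentrated.

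\begin{lemma}
\label{lem:moments}
Let $P$ have a $\lambda$-contracting law $\pi$, and let $a\in[-1,1]^N$. Put $r=\ip{a}{P-\bar\pi}$ and $v=\ip{a^2}{\bar\pi}$. Then
\begin{equation}
\E r^2\le\lambda v .
\label{eq:second}
\end{equation}
Moreover, if $\Delta$ is any conditional expectation of $r$ and $L\ge1$, then
\begin{equation}
\E\Delta^4\le32\lambda L\,\E\Delta^2+1024\lambda^2ve^{-L}.
\label{eq:fourth}
\end{equation}
\end{lemma}

\begin{IEEEproof}[Proof of Lemma~\ref{lem:moments}]
If $v=0$, then $r=0$ almost surely, so assume $v>0$. Let $\varphi(t)=\ln\ip{e^{ta}}{\bar\pi}-t\ip{a}{\bar\pi}$. Using (\ref{eq:gibbs}) on $T$, then the contraction property, and then (\ref{eq:gibbs}) on $[N]$, we obtain
\begin{align}
\ln\E e^{tr}&=\max_\rho\big\{t\ip{a}{\bar\rho-\bar\pi}-\KL{\rho}{\pi}\big\}\nonumber\\
&\le\lambda^{-1}\max_\rho\big\{\lambda t\ip{a}{\bar\rho-\bar\pi}-\KL{\bar\rho}{\bar\pi}\big\}
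\le\lambda^{-1}\varphi(\lambda t).
\label{eq:mgf}
\end{align}
Since $\ln x\le x-1$, we have $\varphi(t)\le\ip{e^{ta}-1-ta}{\bar\pi}\le\frac12vt^2e^{|t|}$. Comparing second-order terms in (\ref{eq:mgf}) at $t=0$ proves (\ref{eq:second}).

Next we derive a subgaussian bound of the Kearns--Saul type \cite{KS98}. Let $\gamma=\ln(e/v)\ge1$. If $|t|\le\gamma/2$, then $\varphi(t)\le\frac12t^2e^{1-\gamma/2}\le t^2/\gamma$. If $|t|>\gamma/2$, then $\varphi(t)\le2|t|\le4t^2/\gamma$. By (\ref{eq:mgf}) and Jensen's inequality, $\E e^{t\Delta}\le\exp(4\lambda t^2/\gamma)$ for all real $t$. Let $Z=\Delta^2/(16\lambda)$. For $t\ge1$, Chernoff's bound and $\gamma t\ge\gamma-1+t$ give
\[
\Prob(Z>t)\le2e^{-\gamma t}\le2ve^{-t}.
\]
Therefore $\E(Z-L)_+^2\le4ve^{-L}$. Taking expectations in $Z^2\le2LZ+(Z-L)_+^2$ and multiplying by $256\lambda^2$ proves (\ref{eq:fourth}).
\end{IEEEproof}

\subsection{A Quadratic Gaussian Process on a Relative Entropy Ball}

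\begin{proposition}
\label{prop:core}
Let $q$ be a strictly positive probability vector on $[N]$. Let $a_1,\ldots,a_m\in[-1,1]^N$, $w\in\mathbb{R}^m$, and $0<R\le V$. Let $T$ be a nonempty set of probability vectors $p$, each of which satisfies
\[
\KL{p}{q}\le\Lambda,\qquad\sum_kw_k^2\ip{a_k}{p}^2\le R^2,\qquad\sum_kw_k^2\ip{a_k^2}{p}\le V^2 .
\]
Then, with $L\triangleq\ln(eV^2/R^2)$,
\[
\E\sup_{p\in T}\sum_kg_kw_k\ip{a_k}{p}^2\le110\,R\sqrt{\Lambda L}.
\]
\end{proposition}

\begin{IEEEproof}[Proof of Proposition~\ref{prop:core}]
By separability and monotone convergence, we may assume that $T$ is finite. We first record a bound for linear processes: for every fixed $h\in\mathbb{R}^m$,
\begin{equation}
\E\max_{p\in T}\sum_kg_kh_k\ip{a_k}{p}\le\sqrt{2\Lambda}\,\norm{h}_2 .
\label{eq:linear}
\end{equation}
Indeed, each entry of $G=\sum_kg_kh_ka_k$ is a centered Gaussian variable of variance at most $\norm{h}_2^2$. For $t>0$, (\ref{eq:gibbs}) and Jensen's inequality give
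$t\,\E\max_p\ip{G}{p}\le\Lambda+\E\ln\ip{e^{tG}}{q}\le\Lambda+t^2\norm{h}_2^2/2$.
Optimizing over $t$ proves (\ref{eq:linear}).

Let $P=P(g)\in T$ maximize the quadratic process, with ties broken in a fixed order. Let $\pi_0$ be the law of $P$, and delete from $T$ the points of mass zero. With $f_k=\ip{a_k}{P}$, the quantity to be bounded is $\E\sum_kg_kw_kf_k^2$. Put $\lambda_j=2^{-j}$.

\textit{(Step 1: the filtration.)}
We construct finitely valued random variables $U_1,U_2,\ldots$ and random measures $\pi_j$ on $T$. The measure $\pi_j$ will be $\lambda_j$-contracting and measurable with respect to $\mathcal F_j=\sigma(U_1,\ldots,U_j)$, where $\mathcal F_0$ is trivial. On each atom of $\mathcal F_{j-1}$, decompose $\pi_{j-1}=\sum_u\alpha_u\pi^u$ by Lemma~\ref{lem:split} with $\lambda=\lambda_j$. Using fresh randomness, draw $U_j$ according to
\[
\Prob(U_j=u\mid g,\mathcal F_{j-1})=\alpha_u\,\pi^u(P)/\pi_{j-1}(P),
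\]
and set $\pi_j=\pi^{U_j}$. By induction, $\pi_j(P)>0$ almost surely.

The product of these probabilities telescopes. Hence the probability of an atom of $\mathcal F_j$, given $g$, is a constant times $\pi_j(P(g))/\pi_0(P(g))$. By Bayes' rule, the law of $g$ given $\mathcal F_j$ has density $\pi_j(P(\cdot))/\pi_0(P(\cdot))$ with respect to the Gaussian measure. It follows that, given $\mathcal F_j$, the law of $P$ is $\pi_j$ and the law of $g$ has relative entropy $\KL{\pi_j}{\pi_0}$.

Let $\iota_j=\E\,\KL{\pi_j}{\pi_0}$. Applying Lemma~\ref{lem:T2} on each atom, and enlarging the probability space, we find a standard Gaussian vector $g^{(j)}$ such that
\begin{equation}
g^{(j)}\text{ is independent of }\mathcal F_j,\qquad\E\norm{g-g^{(j)}}_2^2\le2\iota_j .
\label{eq:coupling}
\end{equation}

\textit{(Step 2: the entropy budget.)}
By (\ref{eq:mixture}) and (\ref{eq:cost}),
\[
0\le\lambda_j(\iota_j-\iota_{j-1})=\lambda_j\E\,\KL{\pi_j}{\pi_{j-1}}\le\E\,\KL{\bar\pi_j}{q}-\E\,\KL{\bar\pi_{j-1}}{q}.
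\]
Convexity gives $0\le\KL{\bar\pi_j}{q}\le\Lambda$. Hence $\sum_{j\ge1}\lambda_j(\iota_j-\iota_{j-1})\le\Lambda$. Since $\iota_0=0$, the sequence $\lambda_j$ decreases, and $\sum_{j\ge i}\lambda_{j-1}=4\lambda_i$, we conclude that
\begin{equation}
\lambda_j\iota_j\le\Lambda\quad\text{for all }j,\qquad\sum_{j\ge1}\lambda_{j-1}\iota_j\le4\Lambda .
\label{eq:budget}
\end{equation}

\textit{(Step 3: the martingale expansion.)}
Define $f_{j,k}=\E[f_k\mid\mathcal F_j]=\ip{a_k}{\bar\pi_j}$ and $r_{j,k}=f_k-f_{j,k}$. Let $\Delta_{0,k}=f_{0,k}$ and, for $j\ge1$,
\[
\Delta_{j,k}=f_{j,k}-f_{j-1,k}=\E[r_{j-1,k}\mid\mathcal F_j].
\]
Let $v_{j,k}=\ip{a_k^2}{\bar\pi_j}$. Then $v_{j,k}\le1$ and $\sum_kw_k^2v_{j,k}\le V^2$. By (\ref{eq:second}),
\begin{equation}
\E[r_{j,k}^2\mid\mathcal F_j]\le\lambda_jv_{j,k}\le\lambda_j .
\label{eq:residual}
\end{equation}
Put $\tau_j^2=\E\sum_kw_k^2\Delta_{j,k}^2$. Orthogonality of martingale differences gives $\sum_{j\ge0}\tau_j^2\le R^2$. Jensen's inequality and (\ref{eq:residual}) give $\tau_j^2\le\lambda_{j-1}V^2$ for $j\ge1$. Let $j_0=\lceil\log_2(V^2/R^2)\rceil$, so that $j_0+1\le2L$. Using the first bound for $j\le j_0$ and the second for $j>j_0$, we get
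\begin{equation}
\sum_{j\ge0}\tau_j\le R\sqrt{j_0+1}+\frac{2^{-j_0/2}V}{1-2^{-1/2}}\le5R\sqrt L .
\label{eq:tau}
\end{equation}
Since $f_k=\Delta_{0,k}+r_{0,k}$ and $r_{j-1,k}=\Delta_{j,k}+r_{j,k}$, we have, for every $i\ge0$,
\[
f_k^2=\sum_{j=0}^i\big(2\Delta_{j,k}r_{j,k}+\Delta_{j,k}^2\big)+r_{i,k}^2 .
\]
By $|r_{i,k}|\le2$ and (\ref{eq:residual}), $|\E g_kr_{i,k}^2|\le2\sqrt{\lambda_i}\to0$. It remains to bound the sums over $j$ of
\[
\mathsf A_j=2\,\E\sum_kg_kw_k\Delta_{j,k}r_{j,k}
\qquad\text{and}\qquad
\mathsf B_j=\E\sum_kg_kw_k\Delta_{j,k}^2 .
\]

\textit{(Step 4: the cross terms.)}
Write $g=(g-g^{(j)})+g^{(j)}$. Since $\Delta_{j,k}$ is $\mathcal F_j$-measurable, the Cauchy--Schwarz inequality and (\ref{eq:coupling})--(\ref{eq:residual}) give
\[
\E\sum_k(g_k-g_k^{(j)})w_k\Delta_{j,k}r_{j,k}\le\sqrt{2\iota_j}\,\sqrt{\lambda_j}\,\tau_j\le\sqrt{2\Lambda}\,\tau_j .
\]
In the other part, substitute $r_{j,k}=\ip{a_k}{P}-f_{j,k}$. The terms with $f_{j,k}$ have mean zero, because $g^{(j)}$ is independent of $\mathcal F_j$. Bound the remaining sum by its maximum over $T$, and apply (\ref{eq:linear}) conditionally on $\mathcal F_j$ with $h_k=w_k\Delta_{j,k}$:
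\[
\E\sum_kg_k^{(j)}w_k\Delta_{j,k}r_{j,k}\le\E\max_{p\in T}\sum_kg_k^{(j)}w_k\Delta_{j,k}\ip{a_k}{p}\le\sqrt{2\Lambda}\,\tau_j .
\]
Thus $\mathsf A_j\le4\sqrt{2\Lambda}\,\tau_j$. By (\ref{eq:tau}), all partial sums of the $\mathsf A_j$ are at most $30R\sqrt{\Lambda L}$.

\textit{(Step 5: the square terms.)}
We have $\mathsf B_0=0$, since $\Delta_{0,k}$ is deterministic. For $j\ge1$, the vector $g^{(j)}$ contributes nothing to $\mathsf B_j$, by independence. Hence
\[
\mathsf B_j\le\sqrt{2\iota_j}\,\Big(\E\sum_kw_k^2\Delta_{j,k}^4\Big)^{1/2}.
\]
Applying (\ref{eq:fourth}) on each atom of $\mathcal F_{j-1}$ gives
\[
\E\sum_kw_k^2\Delta_{j,k}^4\le\lambda_{j-1}\big(32L\tau_j^2+1024\lambda_{j-1}V^2e^{-L}\big).
\]
Note that $V^2e^{-L}=R^2/e$. By the Cauchy--Schwarz inequality in $j$ and (\ref{eq:budget}), all partial sums of the $\mathsf B_j$ are at most
\[
\Big(2\sum_{j\ge1}\lambda_{j-1}\iota_j\Big)^{1/2}\Big(32LR^2+\frac{2048}{e}R^2\Big)^{1/2}\le\sqrt{8\Lambda\cdot786LR^2}\le80R\sqrt{\Lambda L}.
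\]
Adding the bounds of Steps 4 and 5 finishes the proof.
\end{IEEEproof}

\subsection{Proof of Theorem~\ref{thm:khintchine}}
\label{app:khintchine}

Discard the pairs in which a vector is zero, and assume that some pair remains. Let $w_k=\norm{\xi_k}_\infty\norm{\zeta_k}_\infty$, $\hat\xi_k=\xi_k/\norm{\xi_k}_\infty$, and $\hat\zeta_k=\zeta_k/\norm{\zeta_k}_\infty$. For all $x\in\Sigma_s$,
\begin{equation}
\sum_kw_k^2|\hat\xi_k^*x|^2\le Q^2,\qquad\sum_kw_k^2|\hat\zeta_k^*x|^2\le Q^2 .
\label{eq:Q}
\end{equation}
We have $\re(x'^*\hat\zeta_k\hat\xi_k^*x)=\re(\hat\xi_k^*x)\re(\hat\zeta_k^*x')+\im(\hat\xi_k^*x)\im(\hat\zeta_k^*x')$. Since $\Sigma_s$ is invariant under unimodular scalars, it follows for either field that
\[
\Big\Vert\sum_kg_k\zeta_k\xi_k^*\Big\Vert_{(s)}\le2\max_{x,x'\in\Sigma_s}\sum_kg_kw_k\re(\hat\xi_k^*x)\re(\hat\zeta_k^*x').
\]
Define vectors in $\mathbb{R}^{4n}$ by
\[
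h=(\re x,\im x,\re x',\im x'),\qquad b_k=(\re\hat\xi_k,\im\hat\xi_k,\re\hat\zeta_k,\im\hat\zeta_k).
\]
Then $\ip{b_k}{h}=\re(\hat\xi_k^*x)+\re(\hat\zeta_k^*x')$. The identity $4tt'=(t+t')^2-(t-t')^2$ and the symmetries $x'\mapsto-x'$ and $g\mapsto-g$ yield
\begin{equation}
\E\Big\Vert\sum_kg_k\zeta_k\xi_k^*\Big\Vert_{(s)}\le\E\max_h\sum_kg_kw_k\ip{b_k}{h}^2,
\label{eq:polar}
\end{equation}
where $h$ ranges over the vectors arising from $x,x'\in\Sigma_s$.

Each such $h$ is $4s$-sparse with $\norm{h}_2^2\le2$, so $\norm{h}_1\le\sqrt{8s}$. On the alphabet $\{0\}\cup([4n]\times\{+,-\})$, define
\begin{align*}
p_h(i,\pm)&=\frac{\max(\pm h_i,0)}{\sqrt{8s}},& a_k(i,\pm)&=\pm(b_k)_i,& q(i,\pm)&=\frac1{16n},\\
p_h(0)&=1-\frac{\norm{h}_1}{\sqrt{8s}},& a_k(0)&=0,& q(0)&=\frac12 .
\end{align*}
Then $p_h$ and $q$ are probability vectors, $\norm{a_k}_\infty\le1$, and $\ip{b_k}{h}=\sqrt{8s}\,\ip{a_k}{p_h}$. By Jensen's inequality,
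\[
\KL{p_h}{q}\le\ln\ip{p_h/q}{p_h}\le\ln(2+4n/s)\le2\ln(en/s).
\]
Applying (\ref{eq:Q}) to $x$ and $x'$, and then to the standard basis vectors, gives
\[
\sum_kw_k^2\ip{a_k}{p_h}^2\le\frac{4Q^2}{8s},\qquad
\sum_kw_k^2\ip{a_k^2}{p_h}\le\max_i\sum_kw_k^2(b_k)_i^2\le Q^2 .
\]
Proposition~\ref{prop:core} therefore applies with $\Lambda=2\ln(en/s)$, $R=Q/\sqrt{2s}$, $V=Q$, and $L=\ln(2es)\le2\ln(es)$. The right-hand side of (\ref{eq:polar}) is at most
\[
8s\cdot110\cdot\frac{Q}{\sqrt{2s}}\cdot2\sqrt{\ln(es)\ln(en/s)}\le1250\,Q\sqrt{\Gamma_s}.
\]

\subsection{Proof of Theorem~\ref{thm:main}}
\label{app:main}

Let $C_0=1250\sqrt{2\pi}$ and $Z=m\norm{\tPsi^*\Psi-\E\tPsi^*\Psi}_{(s)}$. Define the bounded random variables
\[
Y=\Big\Vert\sum_k\norm{\zeta_k}_\infty^2\xi_k\xi_k^*\Big\Vert_{(s)},\qquad
\widetilde Y=\Big\Vert\sum_k\norm{\xi_k}_\infty^2\zeta_k\zeta_k^*\Big\Vert_{(s)} .
\]
The vectors $h_k=\norm{\zeta_k}_\infty\xi_k$ satisfy $\norm{h_k}_\infty\le B$ and $Y=\norm{\sum_kh_kh_k^*}_{(s)}$. For the pairs $(h_k,h_k)$, the parameter $Q^2$ of Theorem~\ref{thm:khintchine} is at most $B^2Y$. We use (\ref{eq:sigma}) and (\ref{eq:sym}), apply that theorem conditionally on the rows, and use Jensen's inequality. The result is
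\[
\E Y\le m\sigma^2+C_0B\sqrt{\Gamma_s}\sqrt{\E Y}.
\]
Hence $\sqrt{\E Y}\le\sigma\sqrt m+C_0B\sqrt{\Gamma_s}$, and the same holds for $\widetilde Y$. The same steps for the pairs $(\xi_k,\zeta_k)$ give
\begin{equation}
\E Z\le C_0\sqrt{\Gamma_s}\,\big[(\E Y)^{1/2}+(\E\widetilde Y)^{1/2}\big]\le2C_0\sigma\sqrt{m\Gamma_s}+2C_0^2B\Gamma_s .
\label{eq:EZ}
\end{equation}

Now $Z$ is the supremum of $\sum_k\re[x'^*(\zeta_k\xi_k^*-\E\zeta_k\xi_k^*)x]$ over a countable dense subset of $\Sigma_s\times\Sigma_s$. Since $\norm{x}_1,\norm{x'}_1\le\sqrt s$, each summand is bounded by $\kappa=2sB$. The sum of the variances is at most
\[
s\sum_k\E\norm{\zeta_k}_\infty^2|\xi_k^*x|^2\le sm\sigma^2\triangleq v .
\]
By Lemma~\ref{lem:KR}, with probability at least $1-e^{-\ell}$,
\[
Z\le\E Z+\sqrt{(2v+4\kappa\E Z)\ell}+3\kappa\ell\le2\E Z+\sigma\sqrt{2ms\ell}+8Bs\ell .
\]
Together with (\ref{eq:EZ}), this proves (\ref{eq:tail}). The last assertion follows by taking $\ell=\ln\eta^{-1}$.

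\subsection{Proof of Theorem~\ref{thm:frame}}
\label{app:frame}

For the vectors in (\ref{eq:frame}),
\[
\E\norm{\zeta_k}_\infty^2\xi_k\xi_k^*=\int\frac{\norm{\tD^*\widetilde\phi_\omega}_\infty^2}{\nu'(\omega)}\,D^*\phi_\omega\phi_\omega^*D\,d\mu(\omega)\preceq\tK_\nu^2D^*\Phi\Phi^*D .
\]
Likewise, $\E\norm{\xi_k}_\infty^2\zeta_k\zeta_k^*\preceq K_\nu^2\tD^*\widetilde\Phi\widetilde\Phi^*\tD$. We may thus take $\sigma^2=\Xi$ and $B=K_\nu\tK_\nu\le\Xi(\beta\tbeta)^{-1/2}$. Let $d_1$ and $\widetilde d_1$ be the first columns of $D$ and $\tD$. By the Cauchy--Schwarz inequality in $L_2(\mu)$,
\[
\delta\le1-\theta_s(\tD^*D)\le|\widetilde d_1^*d_1|=|\ip{\widetilde\Phi^*\widetilde d_1}{\Phi^*d_1}|\le(\beta\tbeta)^{1/2}.
\]
Hence $\sigma^2\delta^{-2}+B\delta^{-1}\le2\Xi\delta^{-2}$. Theorem~\ref{thm:main} gives the first conclusion with probability at least $1-\eta/2$. Halving $\eta$ only affects the constant, since $\Gamma_s\ge s$.

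The pair $(\widehat\Psi,\widehat\Psi)$ has $\E\widehat\Psi^*\widehat\Psi=\tD^*\widetilde\Phi\widetilde\Phi^*\tD$, and parameters $B=\tK_\nu^2$ and $\sigma^2=\tK_\nu^2\tbeta$. For accuracy $\tbeta$, the prefactor in (\ref{eq:m}) is $2\tK_\nu^2/\tbeta\le2\Xi/(\beta\tbeta)\le2\Xi\delta^{-2}$. So (\ref{eq:tail}) gives the second conclusion with probability at least $1-\eta/2$.

\subsection{Proof of Corollary~\ref{cor:bos}}
\label{app:bos}

Let $\norm{x}_1\le\sqrt s\norm{x}_2$. Split $x$ into blocks of $s$ entries, in order of decreasing modulus. The Euclidean norms of the blocks sum to at most $\norm{x}_2+\norm{x}_1/\sqrt s\le2\norm{x}_2$. Hence $|x^*Mx|\le4\norm{M}_{(s)}\norm{x}_2^2$ for every $M$. It suffices to show that $X=\norm{\Psi^*\Psi-I_n}_{(s)}\le\delta/4$.

In the first model, this is Theorem~\ref{thm:main} with $B=\sigma^2=K^2$. In the second, apply the theorem to $n$ independent pairs $\xi_k=\zeta_k$, where $\xi_k^*$ is $\sqrt{n/m}$ times the $k$th row of $F$ if that row is kept, and zero otherwise. Then $B=\sigma^2=K^2n/m$, and (\ref{eq:tail}) gives the same bound.

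For the third model, let $\ell=\max(1,\ln\eta^{-1})$. If the rows of $F$ are drawn with replacement, integrating (\ref{eq:tail}) bounds $(\E X^\ell)^{1/\ell}$ by a constant times its right-hand side. The expectation of a convex function of a sum of vectors sampled from a finite population does not increase when the sampling is without replacement \cite{Hoe63,GN10}. The moment bound therefore carries over, and $\Prob\big(X>e(\E X^\ell)^{1/\ell}\big)\le e^{-\ell}\le\eta$.

\subsection{Proof of Theorem~\ref{thm:lower}}
\label{app:lower}

Rounding $s$ down to a power of two does not increase $\theta_s$, and changes $s$ and $\Gamma_s$ by bounded factors. So assume that $s=2^r$ with $1\le r\le b$.

\textit{(Step 1: test vectors.)}
Let $U$ be an $r$-dimensional subspace of the $b$-dimensional space of labels, and let $S=\omega_0+U^\perp$. The vector $x_S$ with entries $s^{-1/2}(-1)^{u\cdot\omega_0}1_U(u)$ is an $s$-sparse unit vector, and $|\phi_\omega^*x_S|^2=s1_S(\omega)$. There are at least $2^{r(b-r)}$ subspaces $U$, and each gives $2^r$ cosets. The number $M$ of sets $S$ thus satisfies
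\[
s\ln M\ge sr(b-r+1)\ln2\ge c\,\Gamma_s .
\]
Each $S$ has measure $1/s$. Two distinct such sets share at most half of their points, so their symmetric difference has measure at least $1/s$.

Let $t_{S,k}=\chi_k1_S(\omega_k)$ and $p=\sigma^2/(B^2s)\le1/2$. Then $\Prob(t_{S,k}\ne0)=p$ and $\E t_{S,k}=1/(Bs)\le p$. Testing with the vectors $x_S$ gives
\begin{equation}
\theta_s(\tPsi^*\Psi)\ge\frac{Bs}{m}Z,\qquad Z\triangleq\max_S\Big|\sum_{k=1}^m(t_{S,k}-\E t_{S,k})\Big| .
\label{eq:test}
\end{equation}
If $mp<1/2$, then $\sum_kt_{S,k}$ is an integer with mean $m/(Bs)<1/2$. In that case $Z\ge m/(Bs)$, so $\theta_s\ge1$ always, contrary to the hypothesis. From now on, $mp\ge1/2$.

\textit{(Step 2: the term $\Gamma_s$.)}
Suppose first that $mp\ge16\ln M$. For $S\ne S'$, the variable $\sum_k(t_{S,k}-t_{S',k})^2$ is binomial with mean at least $mp$. By Chernoff's bound, it is below $mp/2$ with probability at most $e^{-mp/8}\le M^{-2}$. So, with probability at least $1/2$, all the vectors $(t_{S,k})_k$ are $\sqrt{mp/2}$-separated. Since $\E t_{S,k}$ does not depend on $S$, (\ref{eq:sym}) and Lemma~\ref{lem:sudakov} give
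\[
2\E Z\ge\E\max_S\sum_k\epsilon_kt_{S,k}\ge c\sqrt{mp\ln M}.
\]
The ratio $\E Z/m$ is nonincreasing in $m$, because an average of $m+1$ terms is the mean of its leave-one-out averages. Comparing smaller $m$ with $\lceil16p^{-1}\ln M\rceil$, we obtain in all cases
\[
\E Z\ge c\min\{mp,\sqrt{mp\ln M}\}.
\]
As $mp\ge1/2$, this implies $\E Z\ge c\sqrt{mp}$. Lemma~\ref{lem:KR} then gives $\operatorname{Var}Z\le mp+4\E Z\le C(\E Z)^2$. By the Paley--Zygmund inequality, $Z\ge\E Z/2$ with probability at least $c$. Using (\ref{eq:test}) and $Bsp=\sigma^2/B\ge1$, we conclude that
\begin{equation}
\Prob\Big(\theta_s(\tPsi^*\Psi)\ge c\min\big\{1,\sigma\sqrt{\Gamma_s/m}\big\}\Big)\ge c .
\label{eq:low1}
\end{equation}

\textit{(Step 3: the term $s\ln\eta^{-1}$.)}
Fix one set $S$ and an integer $\ell\ge1$. Let $(t'_{S,k})_k$ be an independent copy of $(t_{S,k})_k$. The differences $t_{S,k}-t'_{S,k}$ are independent symmetric integers, each nonzero with probability at least $2p(1-p)\ge p$. The number $N$ of nonzero differences is therefore at least $mp/2$ with probability at least $1-e^{-1/16}$.

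On that event, condition on the absolute values of the differences. Divide the nonzero ones into $\ell'=\min(\ell,N)$ groups of at least $N/(2\ell')$ terms each. A weighted sum of random signs has fourth moment at most three times its squared variance. By the Paley--Zygmund inequality and symmetry, each group sum is at least $\frac12\sqrt{N/(2\ell')}$ with probability at least $3/32>e^{-3}$. The total is then at least $\sqrt{N\ell'/8}$ with conditional probability at least $e^{-3\ell}$. When this happens, one of the two centered sums has at least half this modulus. Hence
\[
\Prob\big(Z\ge c\min\{mp,\sqrt{mp\ell}\}\big)\ge\tfrac12(1-e^{-1/16})e^{-3\ell}>e^{-7\ell},
\]
and, by (\ref{eq:test}),
\begin{equation}
\Prob\Big(\theta_s(\tPsi^*\Psi)\ge c\min\big\{1,\sigma\sqrt{s\ell/m}\big\}\Big)>e^{-7\ell}.
\label{eq:low2}
\end{equation}

Take $\ell=\lfloor\frac17\ln\eta^{-1}\rfloor$. If $c_0$ is small enough, then $\ell\ge1$ and both probabilities in (\ref{eq:low1}) and (\ref{eq:low2}) exceed $\eta$. The hypothesis forces both thresholds to be at most $\delta$. Since $\delta<c_0\le c$, neither minimum equals $1$. Therefore $m\ge c^2\sigma^2\delta^{-2}\max\{\Gamma_s,s\ell\}$, which proves the theorem.

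\end{document}
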